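\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Gt}{\Gamma^{(top)}_R}
\begin{document}

\centerline{\Large\bf Norm-microstates of Braid Groups and of}
\vspace{0.4cm}
\centerline{\Large\bf Iterated Extensions of a-T-menable Groups}
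\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract: } We prove that the reduced C$^*$ algebra of every braid group is an MF algebra. This is a case of a theorem about the groups obtained from finite graphs of a-T-menable groups by repeated extensions with a-T-menable kernel and exact quotient. For such a group, every tracial microstate of the reduced C$^*$ algebra is close to a norm-microstate of almost the same size. Hence the group has strongly convergent approximate representations if and only if it is hyperlinear. When the trace is unique, the topological free entropy dimension of every family of self-adjoint generators equals its free entropy dimension. Further examples include mapping class groups of genus at most two and iterated semidirect products of free groups.

\vspace{0.2cm}\noindent{\bf Keywords:} Topological free entropy dimension, MF algebra, strong convergence, braid group

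\vspace{0.2cm}\noindent{\bf 2020 Mathematics Subject Classification:} Primary 46L54, Secondary 46L05, 19K35, 20F36

\section{Introduction}

Voiculescu's free entropy dimension $\delta_0$ counts the tuples of matrices whose moments are close to those of a given tuple in a finite von Neumann algebra (see \cite{V3}). In \cite{Voi} he replaced moments by norms of polynomials and obtained the topological free entropy dimension $\delta_{top}$. We call the two kinds of matrix models tracial microstates and norm-microstates.

Hadwin and Shen compared the two dimensions in \cite{HS}. They proved that $\delta_{top}\le\delta_0$ in a C$^*$ algebra with a unique tracial state. They also proved that $\delta_{top}\ge1$ if, in addition, the algebra is simple and infinite dimensional and norm-microstates exist. The last condition, which they call the approximation property, is the MF property of Blackadar and Kirchberg \cite{BK}. With the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT}, they obtained the value $1$ for all generators of $C^*_r(F_p\times F_p)$. Two questions remain. When do norm-microstates exist, and when is the upper bound $\delta_0$ attained? The second question has to be asked for each family of generators. Indeed, $\delta_{top}$ equals $n$ for $n$ free semicircular elements \cite{Voi}, while the C$^*$ algebras they generate are isomorphic for all $n\ge2$ \cite{Sh2}.

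For reduced group C$^*$ algebras, the first question is the problem of strong convergence. It has a positive answer for free groups \cite{HT}, amenable groups \cite{TWW}, amenable-by-free groups \cite{RS}, limit groups \cite{LM}, and right-angled Artin groups and hence virtually special groups \cite{MT}. Graph products and doubles over separable subgroups are treated in \cite{GKMP}, and certain extensions in \cite{GKM}. To our knowledge, these results do not cover the braid groups $B_n$ for general $n$, or general semidirect products of free groups.

In this paper we answer both questions for a class $\cP$ of countable groups. It is the smallest class with the following two properties.
\begin{enumerate}
\item[(P1)] The fundamental group of a finite graph of a-T-menable groups belongs to $\cP$. The edge groups are arbitrary.
\item[(P2)] If $N$ is an a-T-menable normal subgroup of $G$, and $G/N$ is exact and belongs to $\cP$, then $G$ belongs to $\cP$.
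\end{enumerate}
For $G$ in $\cP$, we show that every tracial microstate of $C^*_r(G)$ is close to a norm-microstate (see Theorems 5.1 and 6.3). Thus $G$ has strongly convergent approximate representations if and only if it is hyperlinear (see Theorem 6.1). In particular, $C^*_r(G)$ is MF when $G$ is a braid group, a mapping class group of genus at most two, $\mathrm{Aut}(F_2)$, or a residually finite amalgam of two a-T-menable groups (see Theorem 6.2). We also show that $\delta_{top}\ge\delta_0$ for every family of self-adjoint generators of $C^*_r(G)$. So the upper bound of Hadwin and Shen is an equality when the trace is unique (see Theorem 6.4). Their value $1$ for $F_p\times F_p$ extends to iterated semidirect products of nonabelian free groups (see Theorem 6.5).

The proof uses no asymptotic random matrix theory. We first lift a tracial model to a formal difference of two representations of $C^*_r(G)$ on Hilbert modules over a matrix ultraproduct. The negative part of this difference has trace zero. We then move it, through a finite chain of almost equivariant maps, into a multiple of the regular representation, where it can be cancelled against a small portion of the positive part. The main work is the construction of these chains and their passage through extensions and actions on trees. Groups in $\cP$ need not be a-T-menable, as $\Z^2\rtimes SL_2(\Z)$ shows.

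Several ideas are borrowed. Lifting through the trace-kernel ideal by the universal coefficient theorem comes from Schafhauser \cite{Sch}. Evaluating a homotopy at a quasicentral approximate unit goes back to Connes and Higson \cite{CH}, and is used for lifting problems in \cite{MaTh} and \cite{Shu}. Nested cut-offs occur in Voiculescu's proof of the homotopy invariance of quasidiagonality \cite{V1}. The path of representations attached to a tree is that of Pytlik and Szwarc \cite{PS}; see also Cuntz \cite{Cu}.

The paper is arranged as follows. Section 2 contains the definitions and the quoted results, and section 3 contains three technical lemmas. The chains are built in section 4. In section 5 we prove the lifting theorem. Its consequences for the MF property and for $\delta_{top}$ are drawn in section 6.

\section{Definitions and preliminaries}

\subsection{Ultraproducts of matrix algebras}
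Let $\tau_k$ be the normalized trace on $M_k(\C)$ and $\|\cdot\|_2$ the associated norm. For $B\in M_{k'}(\C)$, let $B^{[k]}$ be the upper left $k\times k$ corner of $B$ if $k\le k'$, and $B\oplus 0\in M_k(\C)$ otherwise.

Fix a free ultrafilter $\alpha$ on $\mathbb N$ and integers $k_n\to\infty$. Let $\cQ$ be the C$^*$ algebra ultraproduct of the $M_{k_n}(\C)$, and put
$$\cJ=\{(x_n)\in\cQ \ | \ \lim_\alpha\|x_n\|_2=0\},\qquad \cM=\cQ/\cJ .$$
Let $q:\cQ\to\cM$ be the quotient map. The algebra $\cM$ is a II$_1$ factor, so $K_1(\cM)=0$ and its trace identifies $K_0(\cM)$ with $\R$. A sequence of integers $m_n=O(k_n)$ defines an element of $K_0(\cQ)$, whose image in $\R$ is $\lim_\alpha m_n/k_n$.

If $\lim_\alpha k_n'/k_n=1$, we write $\cQ'$ for the C$^*$ algebra ultraproduct of the $M_{k'_n}(\C)$. The map $(B_n)\mapsto q((B_n^{[k_n]}))$ is a surjective trace preserving $*$-homomorphism $q':\cQ'\to\cM$.

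We use the usual diagonal argument \cite[Lemma 3.1]{KR}. Consider countably many conditions on countably many contractions in $\cQ$, each saying that a polynomial with coefficients in $\cQ$ vanishes or lies in $\cJ$. They can all be met, provided finitely many of them can always be met approximately.

\subsection{Microstates and the two dimensions}
Let $x=(x_1,\ldots,x_d)$ be self-adjoint generators of a unital C$^*$ algebra with a tracial state $\tau$, and fix $R>\max\|x_i\|$. Let $P_1,P_2,\ldots$ list the noncommutative polynomials with rational complex coefficients. The set $\Gt(x;k,\epsilon,P_1,\ldots,P_r)$ consists of the $d$-tuples $B$ of self-adjoint $k\times k$ matrices of norm at most $R$ such that
$$\big|\,\|P_j(B)\|-\|P_j(x)\|\,\big|\le\epsilon\qquad(1\le j\le r).$$
The set $\Gamma_R(x;k,m,\gamma)$ is defined in the same way, except that one asks the moments of degree at most $m$ to be within $\gamma$ of those of $x$.

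Let $\nu_2(\Sigma,\omega)$ be the least number of open $\|\cdot\|_2$-balls of radius $\omega$, centered in $\Sigma$, that cover $\Sigma$. By \cite[Remark 2.4 and Proposition 5.1]{HS} and \cite{J1},
\begin{align}
\delta_{top}(x)&=\limsup_{\omega\to0^+}\ \inf_{r,\epsilon}\ \limsup_{k\to\infty}\frac{\log\nu_2(\Gt(x;k,\epsilon,P_1,\ldots,P_r),\omega)}{-k^2\log\omega},\label{dtop}\\
\delta_0(x)&=\limsup_{\omega\to0^+}\ \inf_{m,\gamma}\ \limsup_{k\to\infty}\frac{\log\nu_2(\Gamma_R(x;k,m,\gamma),\omega)}{-k^2\log\omega}.\label{dzero}
\end{align}

\subsection{Approximation properties of groups}
All groups are countable. We write $\lambda$ for the left regular representation of $G$ and $\tau$ for the canonical trace of $C^*_r(G)$. The group is \emph{hyperlinear} if there is a unital trace preserving $*$-homomorphism $C^*_r(G)\to\cM$ for some sequence $k_n$. Locally residually finite groups are hyperlinear.

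\begin{definition}
The group $G$ is \emph{matricial field} if there are maps $u_n:G\to\mathcal U(k_n)$ such that
$$\|u_n(gh)-u_n(g)u_n(h)\|\to0,\qquad \tau_{k_n}(u_n(g))\to\tau(\lambda_g),$$
$$\Big\|\sum c_gu_n(g)\Big\|\to\Big\|\sum c_g\lambda_g\Big\|$$
for all $g,h\in G$ and all finitely supported $c:G\to\C$.
\end{definition}

This is the terminology of \cite{GKMP}. If $G$ is matricial field, then $C^*_r(G)$ is an MF algebra.

A group is \emph{a-T-menable} if the constant function $1$ is a pointwise limit of normalized positive definite functions that vanish at infinity. This property passes to subgroups, finite products and finite extensions \cite{CCJJV}.

\begin{definition}
A countable $G$-set $Y$ has \emph{property (F)} if, for every finite $S\subset G$ and $\epsilon>0$, there are a finite set $F\subset Y$ and unit vectors $\kappa_p\in\ell^2(F)\subset\ell^2(Y)$, for $p\in Y$, such that
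$$\|s\cdot\kappa_p-\kappa_{sp}\|\le\epsilon\qquad(s\in S,\ p\in Y).$$
\end{definition}

A group is exact if and only if it has property (F) as a set acted on by left translation \cite[Theorem 5.1.6]{BO}. Exactness passes to subgroups and extensions \cite{KW}.

\begin{lemma}\label{virt}
Suppose that a subgroup $G_0$ of finite index in $G$ has normal subgroups $1=N_0\subset\cdots\subset N_d=G_0$ with all $N_i/N_{i-1}$ exact and a-T-menable. Then $G\in\cP$.
\end{lemma}
\begin{proof}
After intersecting with the normal core of $G_0$, we may assume that $G_0$ is normal. Put $N_i'=\bigcap_{g\in G}gN_ig^{-1}$, which is a finite intersection. The group $N_i'/N'_{i-1}$ embeds in a finite product of copies of $N_i/N_{i-1}$. So $N_0'\subset\cdots\subset N_d'\subset G$ is a series of normal subgroups of $G$ with exact a-T-menable quotients. Now apply (P2) repeatedly.
\end{proof}

\subsection{Kasparov modules}
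Let $\cA$ and $D$ be unital C$^*$ algebras. By a \emph{Kasparov module over $D$} we mean a triple $(\cE^+,\cE^-,F)$ of the following kind. The $\cE^\pm$ are countably generated Hilbert $D$-modules carrying unital representations $u$ of $\cA$. The operator $F:\cE^-\to\cE^+$ is adjointable, and $F^*F-1$, $FF^*-1$ and $Fu(a)-u(a)F$ are compact. For separable algebras, $KK(\cA,D)$ is the group of homotopy classes of such modules \cite[\S17]{Bl}. A unital $*$-homomorphism $\sigma:\cA\to D$ gives the module $(D,0,0)$, whose class is written $[\sigma]$.

The algebra $\cA$ satisfies the \emph{universal coefficient theorem} (UCT) if the natural sequence
$$0\to\mathrm{Ext}(K_*(\cA),K_{*+1}(D))\to KK(\cA,D)\to\mathrm{Hom}(K_*(\cA),K_*(D))\to0$$
is exact for every separable $D$.

\begin{proposition}\label{uct}
If $G\in\cP$, then $C_r^*(G)$ satisfies the UCT.
\end{proposition}
\begin{proof}
We collect known results. Let $\langle\mathcal{CI}\rangle_G$ be the localizing subcategory of $KK^G$ generated by the algebras induced from finite subgroups, and consider the condition $\C\in\langle\mathcal{CI}\rangle_G$. It says that $G$ has a $\gamma$-element equal to $1$. By \cite{MN}, it implies that every separable $G$-algebra lies in $\langle\mathcal{CI}\rangle_G$ and that $C^*_r(G)$ satisfies the UCT. The condition holds for a-T-menable groups \cite{HK}, and it passes to amalgamated free products and HNN extensions \cite{Tu}. This covers (P1).

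For (P2) we recall the argument of \cite[\S10]{MN}. The inflation functor $KK^{G/N}\to KK^G$ is triangulated and preserves direct sums. It sends $\C$ to $\C$. It sends an algebra induced from a finite subgroup of $G/N$ to an algebra induced from the preimage $H$ of that subgroup. The group $H$ is a finite extension of $N$, so it is a-T-menable, and every separable $H$-algebra lies in $\langle\mathcal{CI}\rangle_H$. Induction maps $\langle\mathcal{CI}\rangle_H$ into $\langle\mathcal{CI}\rangle_G$. Hence $\C\in\langle\mathcal{CI}\rangle_G$.
\end{proof}

\section{Some technical lemmas}

\subsection{} The first lemma says that the ideal $\cJ$ takes up very little room in $\cQ$.

\begin{lemma}\label{small}
The following hold.
\begin{enumerate}
\item For every countable subset of $\cJ$, there is a projection $p\in\cJ$ with $px=xp=x$ for all $x$ in the subset.
\item For every separable C$^*$ subalgebra $D\subset\cQ$, there is a positive contraction $e\in\cJ$ that commutes with $D$ and satisfies $ex=x$ for $x\in D\cap\cJ$.
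\item Let $p,p_0\in\cJ$ be projections, and let $c_1,c_2,\ldots\in\cQ$ be such that each $q(c_l)$ has trace zero. Then there are $v_1,v_2,\ldots\in\cQ$ such that, for all $i,j,l$,
$$v_i^*v_j=\delta_{ij}p,\qquad p_0v_i=0,\qquad v_i^*c_lv_j=0.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $h\in\cJ$ be a convergent sum of positive multiples of the elements $xx^*+x^*x$. Represent $h$ by positive matrices $h_n$ and put $t_n=\tau_{k_n}(h_n)^{1/2}$. Let $p_n$ be the spectral projection of $h_n$ for $(t_n,\infty)$. Then $\tau_{k_n}(p_n)\le t_n$ and $\|(1-p_n)h_n\|\le t_n$. So $p=(p_n)$ lies in $\cJ$ and $(1-p)h=0$.

(2) Apply the diagonal argument to an approximate unit of $D\cap\cJ$ that is quasicentral in $D$.

(3) By the diagonal argument, it suffices to treat $i,j,l\le m$ and to obtain $\|v_i^*c_lv_j\|\le\epsilon$. Represent $p$ and $p_0$ by projections $p_n$ and $p_{0,n}$, and $c_l$ by a bounded sequence $c_{l,n}$. We choose $m\cdot\mathrm{rank}(p_n)$ unit vectors in $\C^{k_n}$, one at a time. At each step, let $L$ be the orthogonal complement of the range of $p_{0,n}$ and of the vectors $z$, $c_{l,n}z$, $c_{l,n}^*z$, for $l\le m$ and $z$ already chosen. Its dimension $d$ is $k_n-o(k_n)$ along $\alpha$, uniformly over the steps.

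If $c$ is the compression of $c_{l,n}$ to $L$, the mean of $|\langle cz,z\rangle|^2$ over the unit sphere of $L$ is
$$\frac{|Tr(c)|^2+Tr(c^*c)}{d(d+1)} .$$
This tends to $0$ along $\alpha$, again uniformly. So for $n$ in a set belonging to $\alpha$, we can always choose a unit vector $z\in L$ with $|\langle c_{l,n}z,z\rangle|\le\epsilon$ for all $l\le m$. The chosen vectors are orthonormal. The compression of $c_{l,n}$ to their span is diagonal and has norm at most $\epsilon$. Split them into $m$ groups of equal size, and let $v_{i,n}$ be a partial isometry from the range of $p_n$ onto the span of the $i$-th group.
\end{proof}

\subsection{} From now on, $S$ is a finite symmetric subset of $G$ containing $1$, and $0<\epsilon<1$. The \emph{defect} of an operator $X$ between the spaces of two unitary representations $\pi$ and $\pi'$ is
$$\mathrm{def}(X)=\max_{s\in S}\|X\pi(s)-\pi'(s)X\|.$$
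We have $\mathrm{def}(X^*)=\mathrm{def}(X)$. For $h\ge0$ we have $\mathrm{def}(h^{1/2})\le\mathrm{def}(h)^{1/2}$, because $\|a^{1/2}-b^{1/2}\|\le\|a-b\|^{1/2}$ for positive operators.

Let $(\pi,H)$ be a unitary representation of $G$, and let $b$ be a positive contraction of finite rank on $H$. Put $t=\epsilon^2$ and
$$K_r=\sum_{x\in S^r}\pi(x)b\pi(x)^*,\qquad h_N(b)=\frac1N\sum_{r=1}^NK_r(K_r+t)^{-1}.$$
Thus $h_N(b)$ is a positive contraction of finite rank. Part (3) of the next lemma is the way we enter the regular representation.

\begin{lemma}\label{cut}
Write $h=h_N(b)$. The following hold.
\begin{enumerate}
\item $h\le t^{-1}K_N$ and $\|(1-h)^{1/2}b^{1/2}\|\le\epsilon$.
\item $\mathrm{def}(h)\le1/N$.
\item There is an operator $Z$ from $H$ to a multiple of the regular representation such that $Z^*Z=h$ and
$$\mathrm{def}(Z)^2\le\frac8N\log\big(1+t^{-1}\|K_{N+1}\|\big).$$
\end{enumerate}
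\end{lemma}
\begin{proof}
The function $y\mapsto y/(y+t)$ is operator monotone, and $b\le K_r\le K_N$ for $r\le N$. So $h\le t^{-1}K_N$ and $1-h\le t(b+t)^{-1}$. The latter gives $b^{1/2}(1-h)b^{1/2}\le t$, and (1) follows. For $s\in S$ we have $\pi(s)K_r\pi(s)^*\le K_{r+1}$, hence $\pi(s)h\pi(s)^*\le h+1/N$. Since $S$ is symmetric, (2) follows.

For a finite set $A\subset G$, define $Y_A:H\to\ell^2(G)\otimes H$ by
$$Y_A\eta=\sum_{x\in A}\delta_x\otimes b^{1/2}\pi(x)^*\eta .$$
Put $K_A=Y_A^*Y_A$ and $L_A=\log(1+t^{-1}K_A)$, so that $K_{S^r}=K_r$. Define $Z_A:H\to\ell^2(G)\otimes H\otimes L^2(t,\infty)$ by
$$(Z_A\eta)(y)=Y_A(K_A+y)^{-1}\eta .$$
Then
$$Z_A^*Z_A=\int_t^\infty K_A(K_A+y)^{-2}\,dy=K_A(K_A+t)^{-1},\qquad (\lambda_g\otimes1)Z_A=Z_{gA}\pi(g).$$

Let $A\subset B$. Put $\eta_A=(K_A+y)^{-1}\eta$ and $\eta_B=(K_B+y)^{-1}\eta$. Since $Y_A^*Y_B=K_A$, expanding the squares gives
$$\|Y_A\eta_A-Y_B\eta_B\|^2+y\|\eta_A-\eta_B\|^2=\langle\eta_A,\eta\rangle-\langle\eta_B,\eta\rangle .$$
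Drop the second term and integrate over $y>t$. This yields
\begin{equation}\label{log}
\|(Z_A-Z_B)\eta\|^2\le\langle(L_B-L_A)\eta,\eta\rangle\qquad(A\subset B).
\end{equation}
In particular, $L_A$ increases with $A$.

For $s\in S$, both $sS^r$ and $S^r$ lie between $S^{r-1}$ and $S^{r+1}$. Comparing each of them with $S^{r+1}$ by \eqref{log}, we get
$$\|(Z_{sS^r}-Z_{S^r})\eta\|^2\le4\langle(L_{S^{r+1}}-L_{S^{r-1}})\eta,\eta\rangle .$$
The sum of the right hand sides over $1\le r\le N$ is at most $8\|L_{S^{N+1}}\|\,\|\eta\|^2$. So the operator $Z\eta=N^{-1/2}(Z_{S^r}\eta)_{r=1}^N$ satisfies (3).
\end{proof}

\subsection{} The last lemma concerns trees. Part (2) is the construction of \cite{PS}.

\begin{lemma}\label{tree}
Let $G$ act on a tree with countable vertex set $V$.
\begin{enumerate}
\item The $G$-set $V$ has property (F).
\item There are unitary representations $\pi_\theta$ of $G$ on $\ell^2(V)$, for $0\le\theta\le1$, such that each $\theta\mapsto\pi_\theta(g)$ is norm continuous, $\pi_0$ is the permutation representation, and $\pi_1$ fixes a unit vector.
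\end{enumerate}
\end{lemma}
\begin{proof}
Fix a vertex $o$.

(1) Put $c=\max_{s\in S}d(o,so)$. For $p\in V$, follow the geodesic from $o$ to $p$ and then repeat $p$ forever. Let $\nu_p$ be the uniform distribution on the first $n$ terms of this sequence. The geodesics from $o$ and $so$ to $sp$ merge within $c$ steps, so $\|s\nu_p-\nu_{sp}\|_1\le2c/n$.

Choose finite subtrees $F_0\subset F_1\subset\cdots$ with $o\in F_0$ and $SF_r\subset F_{r+1}$. Then $F_{r-1}\subset sF_r\subset F_{r+1}$. Let $f_r$ be the nearest point retraction onto $F_r$, and put
$$\mu_p=\frac1N\sum_{r=1}^N(f_r)_*\nu_p .$$
This measure is supported in $F_N$. For a vertex $v$, the point $f_r(v)$ moves monotonically along $[o,v]$ as $r$ grows, and the retraction of $v$ onto $sF_r$ lies between $f_{r-1}(v)$ and $f_{r+1}(v)$. So this retraction equals $f_r(v)$ for all but at most $2d(o,v)$ values of $r$. On the support of $s\nu_p$ we have $d(o,v)\le n+c$. Hence
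$$\|s\mu_p-\mu_{sp}\|_1\le\frac{2c}n+\frac{4(n+c)}N .$$
Choose $n$ large, then $N$ large, and put $\kappa_p=\mu_p^{1/2}$.

(2) For $v\ne o$, let $v^-$ be the neighbor of $v$ closer to $o$. Put $\theta'=(1-\theta^2)^{1/2}$, $\xi_o=\delta_o$ and $\xi_v=\theta\xi_{v^-}+\theta'\delta_v$. Then $\langle\xi_v,\xi_w\rangle=\theta^{d(v,w)}$. For $\theta<1$ these vectors span a dense subspace, so $\pi_\theta(g)\xi_v=\xi_{gv}$ defines a unitary representation. We have $\pi_\theta(g)\delta_v=\delta_{gv}$ when $v\notin[o,g^{-1}o]$. On that finite segment,
$$\pi_\theta(g)\delta_o=\xi_{go},\qquad\pi_\theta(g)\delta_v=\theta'\xi_{gv}-\theta\delta_{gv^-}\quad(v\ne o).$$
These formulas are norm continuous up to $\theta=1$, where $\delta_o$ is fixed.
\end{proof}

\section{Chains of representations}

\subsection{Definition of a chain}

\begin{definition}
An \emph{$(S,\epsilon)$-chain} consists of unitary representations $(\pi_j,H_j)$ of $G$ on separable Hilbert spaces, for $0\le j\le m$, and finite rank contractions $X_j:H_j\to H_{j+1}$, for $0\le j<m$, such that
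\begin{enumerate}
\item[(C0)] $\pi_0$ is the trivial representation on $\C$, and $X_0$ is an isometry;
\item[(C1)] $\mathrm{def}(X_j)\le\epsilon$ for $0\le j<m$;
\item[(C2)] $\|(1-X_j^*X_j)^{1/2}X_{j-1}\|\le\epsilon$ for $1\le j<m$.
\end{enumerate}
We say that $G$ \emph{reaches} a representation $\pi$ if, for all $S$ and $\epsilon$, there is an $(S,\epsilon)$-chain ending at a multiple of $\pi$.
\end{definition}

Condition (C2) says that each map is almost isometric on the range of the one before it. The bound $\epsilon$ is required of each link separately, and the length $m$ is not restricted.

\begin{lemma}\label{link}
Suppose that an $(S,\epsilon)$-chain ends at $(\pi,H)$ with last map $X$, and put $b=XX^*$. Let $\iota$ be an isometry from $H$ to the space of another representation, with $\mathrm{def}(\iota)\le\epsilon/2$. If $N\ge4/\epsilon^2$, then the chain can be continued by $\iota\, h_N(b)^{1/2}$.
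\end{lemma}
\begin{proof}
Condition (C1) follows from Lemma \ref{cut}(2), and (C2) from Lemma \ref{cut}(1).
\end{proof}

\subsection{Passing from a permutation representation to the regular one}
The following proposition is the central step. The stabilizers of distant points of $Y$ cannot be controlled by one finite set of group elements. Property (F) replaces each point by an average of points in a fixed finite set, and a-T-menability is used only there.

\begin{proposition}\label{key}
Let $Y$ be a countable $G$-set with property (F), all of whose stabilizers are a-T-menable. If $G$ reaches $\ell^2(Y)$, then $G$ reaches $\lambda$.
\end{proposition}
\begin{proof}
Fix $S$ and $\epsilon$, and put $t=\epsilon^2$.

\emph{Step 1. An almost equivariant field of vectors.} Choose $F$ and $\kappa_p$ as in property (F), with error $\epsilon/4$. Let $o_1,\ldots,o_l$ represent the orbits that meet $F$, and let $G_i$ be the stabilizer of $o_i$. For $y\in Go_i$, choose $c(y)\in G$ with $c(y)o_i=y$. The elements $c(sy)^{-1}sc(y)$, for $s\in S$ and $y\in F\cap Go_i$, form a finite subset of $G_i$. Choose a normalized positive definite function on $G_i$ that vanishes at infinity and whose cyclic vector is moved at most $\epsilon/4$ by this subset. Extend the function by zero to $G$, and let $(\rho_i,\zeta_i)$ be its GNS representation and cyclic vector.

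Put $\rho=\bigoplus\rho_i$, acting on $H_\rho$, and $\zeta_y=\rho(c(y))\zeta_i$ for $y\in Go_i$. The subspaces $\overline{\mathrm{span}}\,\rho(c(y)G_i)\zeta_i$ are mutually orthogonal for distinct $y$. For $y\in F$ and $s\in S$, the vector $\rho(s)\zeta_y-\zeta_{sy}$ lies in the subspace belonging to $sy$ and has norm at most $\epsilon/4$. Hence the unit vectors $\xi_p=\sum_{y\in F}\kappa_p(y)\zeta_y$ satisfy
\begin{equation}\label{field}
\|\rho(s)\xi_p-\xi_{sp}\|\le\epsilon/2\qquad(s\in S,\ p\in Y).
\end{equation}
They all lie in the finite dimensional space $E=\mathrm{span}\{\zeta_y \ | \ y\in F\}$. Let $P_E$ be the projection onto $E$, and let $\langle S\rangle$ be the subgroup generated by $S$. The coefficients of $\rho$ vanish at infinity, so
$$\chi_n=\sup\{\|P_E\rho(x)P_E\| \ | \ x\in\langle S\rangle\setminus S^n\}\longrightarrow0 .$$
The supremum of the empty set is taken to be $0$.

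\emph{Step 2. Adding $n$ links.} Take an $(S,\epsilon)$-chain ending at a multiple $W_0=\ell^2(Y)\otimes K$ of $\ell^2(Y)$. Let $\sigma_j$ be the tensor product representation on $W_j=W_0\otimes H_\rho^{\otimes j}$. Define isometries
$$\iota_j:W_j\to W_{j+1},\qquad\iota_j(\delta_p\otimes\eta)=\delta_p\otimes\eta\otimes\xi_p .$$
By \eqref{field}, $\mathrm{def}(\iota_j)\le\epsilon/2$. Fix an integer $M\ge4/\epsilon^2$, and continue the chain $n$ times by Lemma \ref{link}, using $h_M$. Let $b_j=XX^*$, where $X$ is the map arriving at $W_j$. By Lemma \ref{cut}(1),
$$b_{j+1}=\iota_jh_M(b_j)\iota_j^*\le t^{-1}\sum_{g\in S^M}\iota_j\sigma_j(g)b_j\sigma_j(g)^*\iota_j^* .$$
Since $b_0\le1$, it follows that
\begin{equation}\label{paths}
b_n\le t^{-n}\sum_{\mathbf g}V_{\mathbf g}V_{\mathbf g}^*,\qquad V_{\mathbf g}=\iota_{n-1}\sigma_{n-1}(g_n)\cdots\iota_0\sigma_0(g_1),
\end{equation}
where $\mathbf g=(g_1,\ldots,g_n)$ runs over the $n$-tuples of elements of $S^M$. Each $V_{\mathbf g}$ is an isometry. Its range lies in
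$$W_0\otimes\rho(x_1)E\otimes\cdots\otimes\rho(x_n)E,\qquad x_i=g_n\cdots g_{i+1}\in S^{Mn}.$$

\emph{Step 3. Decay of overlaps.} Put $\beta(x)=\|b_n^{1/2}\sigma_n(x)b_n^{1/2}\|$, so that $\beta\le1$. Let $x\in\langle S\rangle\setminus S^{(2M+1)n}$. For two tuples $\mathbf g$ and $\mathbf g'$, none of the elements $x_i^{-1}xx_i'$ lies in $S^n$. Therefore
$$\|V_{\mathbf g}^*\sigma_n(x)V_{\mathbf g'}\|\le\prod_{i=1}^n\|P_E\rho(x_i^{-1}xx_i')P_E\|\le\chi_n^n .$$
Let $V$ be the row operator with entries $V_{\mathbf g}$. By \eqref{paths}, $b_n^{1/2}=t^{-n/2}VC$ for a contraction $C$. The matrix $V^*\sigma_n(x)V$ has at most $|S|^{Mn}$ rows and columns. Hence
\begin{equation}\label{decay}
\beta(x)\le\big(t^{-1}|S|^M\chi_n\big)^n\qquad(x\in\langle S\rangle\setminus S^{(2M+1)n}).
\end{equation}

\emph{Step 4. The last link.} Apply Lemma \ref{cut} to $(\sigma_n,W_n)$ and $b=b_n$. The operator $K_{N+1}$ has the same norm as the block matrix $[\,b_n^{1/2}\sigma_n(x^{-1}y)b_n^{1/2}\,]$, indexed by $x,y\in S^{N+1}$. By the Schur test and \eqref{decay},
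$$\|K_{N+1}\|\le\sum_{x\in S^{2N+2}}\beta(x)\le|S|^{(2M+1)n}+|S|^{2N+2}\big(t^{-1}|S|^M\chi_n\big)^n .$$
Fix an integer $D>8(2M+1)\epsilon^{-2}\log|S|$, and take $N=Dn$. Since $\chi_n\to0$, the second term tends to $0$ as $n\to\infty$. So
$$\limsup_{n\to\infty}\ \frac8N\log\big(1+t^{-1}\|K_{N+1}\|\big)\le\frac{8(2M+1)\log|S|}D<\epsilon^2 .$$
For large $n$, the operator $Z$ of Lemma \ref{cut}(3) therefore satisfies (C1). Since $Z^*Z=h_N(b_n)$, it is a finite rank contraction, and it satisfies (C2) by Lemma \ref{cut}(1). It continues the chain to a multiple of $\lambda$.
\end{proof}

\subsection{Chains for groups in $\cP$}

\begin{theorem}\label{reach}
Every group in $\cP$ reaches its regular representation.
\end{theorem}
\begin{proof}
Let $G$ be as in (P1). It acts on its Bass--Serre tree with a-T-menable vertex stabilizers. Start a chain with the fixed unit vector of the representation $\pi_1$ in Lemma \ref{tree}(2). Subdivide $[0,1]$ finely and apply Lemma \ref{link} repeatedly, with $\iota$ the identity of $\ell^2(V)$. This shows that $G$ reaches $\ell^2(V)$. By Lemma \ref{tree}(1) and Proposition \ref{key}, $G$ reaches $\lambda$.

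Let $G$ and $N$ be as in (P2), and suppose that $G/N$ reaches its regular representation. Pulling chains back to $G$, we see that $G$ reaches $\ell^2(G/N)$. The $G$-set $G/N$ has property (F) because $G/N$ is exact, and its stabilizers equal $N$. So Proposition \ref{key} applies again.
\end{proof}

\section{Lifting tracial models to norm models}

In this section $G\in\cP$, $\cA=C^*_r(G)$, and $\sigma:\cA\to\cM$ is a unital trace preserving $*$-homomorphism. On a Hilbert module carrying a representation $u$ of $\cA$, we write $u_g=u(\lambda_g)$.

\subsection{Lifting to a Kasparov module}

\begin{lemma}\label{kk}
There are a separable unital C$^*$ subalgebra $D\subset\cQ$ with $\sigma(\cA)\subset q(D)$, and a class $y\in KK(\cA,D)$, such that $q_*y=[\sigma]$ in $KK(\cA,q(D))$.
\end{lemma}
\begin{proof}
The group $L=\tau_*(K_0(\cA))\subset\R$ is an increasing union of finitely generated free abelian groups $L_m$. Fix a basis of each $L_m$, and define $\ell_{m,n}:L_m\to\Z$ by sending each basis element $a$ to $\lfloor k_na\rfloor$. For $a\in L_m$ we have $\ell_{m,n}(a)/k_n\to a$. So if $m(n)\to\infty$ slowly enough, the formula $\ell(a)=(\ell_{m(n),n}(a))_n$ defines a homomorphism $\ell:L\to K_0(\cQ)$ with $q_*\ell(a)=a$.

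Since $L$ is countable, $\ell$ factors through $K_0(D_0)$ for some separable unital subalgebra $D_0\subset\cQ$. We may assume that $\sigma(\cA)\subset q(D_0)$. By Proposition \ref{uct}, the resulting map $K_0(\cA)\to K_0(D_0)$ is induced by a class in $KK(\cA,D_0)$.

Recall that $K_0(\cM)=\R$ and $K_1(\cM)=0$. By continuity of $K$-theory, we can choose separable subalgebras $D_0\subset D_1\subset\cdots$ of $\cQ$ with two properties. First, $K_1(q(D_i))$ and the kernel of $K_0(q(D_i))\to\R$ map to zero in the $K$-theory of $q(D_{i+1})$. Second, each element of $K_0(q(D_i))$ becomes divisible by every positive integer in $K_0(q(D_{i+1}))$. Let $D$ be the closure of the union, and let $y$ be the image of our class in $KK(\cA,D)$.

Now $K_1(q(D))=0$, and $K_0(q(D))$ is a divisible subgroup of $\R$. By the UCT, a class in $KK(\cA,q(D))$ is determined by the map $K_0(\cA)\to\R$ that it induces. Both $q_*y$ and $[\sigma]$ induce $\tau_*$.
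\end{proof}

\begin{lemma}\label{module}
There is a Kasparov module $(\cH^+,\cH^-,F)$ over $\cQ$, with $\|F\|\le1$, such that $\cH^-\otimes_q\cM=0$ and $\cH^+\otimes_q\cM$ is $\cM$ with $\cA$ acting by $\sigma$.
\end{lemma}
\begin{proof}
Take $D$ and $y$ from Lemma \ref{kk}, and represent $y$ by a Kasparov module over $D$. Its reduction over $q(D)$ is homotopic to the module $(q(D),0,0)$ defined by $\sigma$. The homotopy is a Kasparov module over $C([0,1],q(D))$, whose fibre at $0$ is that reduction. Gluing the two modules along this fibre gives a Kasparov module over the mapping cylinder
$$\mathcal C=\{(d,f)\in D\oplus C([0,1],q(D)) \ | \ q(d)=f(0)\}.$$
Its image under the map $(d,f)\mapsto f(1)$ is $(q(D),0,0)$.

Choose $e$ as in Lemma \ref{small}(2). Since $e$ commutes with $D$, the formula $f\otimes d\mapsto f(1-e)d$ defines a unital $*$-homomorphism $C([0,1],D)\to\cQ$. It vanishes on $C_0((0,1],D\cap\cJ)$, because $(1-e)d=0$ for $d\in D\cap\cJ$. This ideal is the kernel of the surjection $C([0,1],D)\to\mathcal C$ given by $f\mapsto(f(0),q\circ f)$. So we obtain a unital $*$-homomorphism $\psi:\mathcal C\to\cQ$. As $q(e)=0$, we have $q\psi(d,f)=f(1)$.

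Push the glued module forward along $\psi$. The result has the required reductions over $\cM$. A compact perturbation of $F$ makes $\|F\|\le1$.
\end{proof}

The condition on $\cH^-$ means that all its inner products lie in $\cJ$.

\subsection{Regular submodules}

\begin{lemma}\label{room}
Let $K$ be a separable Hilbert space, and let $G$ act on $\cH^-\otimes\ell^2(G)\otimes K$ by $u_g\otimes\lambda_g\otimes1$. There is an equivariant $\cQ$-linear map
$$U:\cH^-\otimes\ell^2(G)\otimes K\to\cH^+$$
that preserves inner products and satisfies $F^*U=0$.
\end{lemma}
\begin{proof}
By Fell's absorption principle, the domain is equivariantly isomorphic to $\ell^2(G)\otimes\cN$, where $\cN=\cH^-\otimes K$ has the trivial action. By Kasparov's stabilization theorem, $\cN$ is a submodule of $\ell^2(\cQ)$. The coordinates of its elements lie in $\cJ$. Applying Lemma \ref{small}(1) to the coordinates of a countable generating set, we find a projection $p\in\cJ$ with $\cN\subset\ell^2(p\cQ)$.

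Choose $\zeta\in\cH^+$ whose image in $\cH^+\otimes_q\cM=\cM$ is $1$, and put $c_g=\langle\zeta,u_g\zeta\rangle$. Then $q(c_g)=\sigma(\lambda_g)$, which has trace zero for $g\ne1$. The elements $c_1-1$ and $\langle F^*u_g\zeta,F^*u_g\zeta\rangle$, for $g\in G$, lie in $\cJ$. Choose a projection $p_0\in\cJ$ for them as in Lemma \ref{small}(1). Then choose $v_i$ as in Lemma \ref{small}(3), for $p$, $p_0$ and the $c_g$ with $g\ne1$. We obtain
$$\langle u_g\zeta v_i,u_h\zeta v_j\rangle=v_i^*c_{g^{-1}h}v_j=\delta_{gh}\delta_{ij}\,p,\qquad F^*u_g\zeta v_i=0 .$$
So the map $U(\delta_g\otimes(y_i)_i)=\sum_iu_g\zeta v_iy_i$ has the required properties.
\end{proof}

\subsection{The lifting theorem}

\begin{theorem}\label{lift}
Let $G\in\cP$, $\cA=C_r^*(G)$, and let $\sigma:\cA\to\cM$ be a unital trace preserving $*$-homomorphism. For every finite set $\mathcal F\subset\cA$ and every $\eta>0$, there are integers $k_n'$ with $\lim_\alpha k_n'/k_n=1$ and a unital completely positive isometry $\varphi:\cA\to\cQ'$ such that $q'\circ\varphi=\sigma$ and
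$$\|\varphi(ab)-\varphi(a)\varphi(b)\|\le\eta\|b\|\qquad(a\in\mathcal F,\ b\in\cA).$$
\end{theorem}
\begin{proof}
Let $S$ and $\epsilon<1/8$ be given; they will be specified at the end. Take $(\cH^+,\cH^-,F)$ from Lemma \ref{module}. By Theorem \ref{reach}, there is an $(S,\epsilon)$-chain $(\pi_j,H_j,X_j)$ with $H_m=\ell^2(G)\otimes K$. Let $G$ act diagonally on $\cH_j=\cH^-\otimes H_j$. By Fell's absorption principle, these actions extend to $\cA$. Let $U:\cH_m\to\cH^+$ be the map of Lemma \ref{room}. Put
$$\cX=\cH_0\oplus\cH_1\oplus\cdots\oplus\cH_{m-1},\qquad\cY=\cH^+\oplus\cH_1\oplus\cdots\oplus\cH_{m-1},$$
and note that $\cH_0=\cH^-$. We shall construct an almost equivariant, almost isometric operator $T:\cX\to\cY$, and compress $\cY$ to its cokernel.

\emph{Step 1. Cut-offs.} From a quasicentral approximate unit of the compact operators on $\cH^-$, choose successively positive contractions $a_0,\ldots,a_{m-1}$ with
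$$\mathrm{def}(a_j)\le\epsilon,\qquad\|(1-a_j^2)^{1/2}a_{j-1}\|\le\epsilon\quad(j\ge1).$$
We take $a_0$ so far out that $d_0=(1-a_0^2)^{1/2}$ satisfies
$$\|d_0(F^*F-1)d_0\|\le\epsilon,\qquad\|(Fu_s-u_sF)d_0\|\le\epsilon\quad(s\in S).$$
Put $Y_j=a_j\otimes X_j:\cH_j\to\cH_{j+1}$ and $d_j=(1-Y_j^*Y_j)^{1/2}$. By (C0), this agrees with the definition of $d_0$. Each $Y_j$ is a compact contraction. By (C1), $\mathrm{def}(Y_j)\le2\epsilon$, and hence $\mathrm{def}(d_j)\le2\sqrt\epsilon$. Since
$$d_j^2\le(1-a_j^2)\otimes1+1\otimes(1-X_j^*X_j),$$
condition (C2) gives
\begin{equation}\label{nest}
\|d_jY_{j-1}\|\le\sqrt2\,\epsilon\qquad(1\le j<m).
\end{equation}

\emph{Step 2. The operator $T$.} Define $\Delta,\Sigma:\cX\to\cY$ by
\begin{align*}
\Delta(\xi_0,\ldots,\xi_{m-1})&=(Fd_0\xi_0,\ d_1\xi_1,\ \ldots,\ d_{m-1}\xi_{m-1}),\\
\Sigma(\xi_0,\ldots,\xi_{m-1})&=(UY_{m-1}\xi_{m-1},\ Y_0\xi_0,\ \ldots,\ Y_{m-2}\xi_{m-2}),
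\end{align*}
and put $T=\Delta+\Sigma$. The operator $UY_{m-1}$ is compact, and in particular adjointable, because $Y_{m-1}$ is compact and $U$ is a bounded module map. Thus $T$ is a compact perturbation of $F\oplus1$. It follows that $1-T^*T$ and $1-TT^*$ are compact.

The operator $\Sigma^*\Sigma$ is diagonal with entries $Y_j^*Y_j$. So $\|\Delta^*\Delta+\Sigma^*\Sigma-1\|\le\epsilon$. By \eqref{nest} and $F^*U=0$, we have $\|\Delta^*\Sigma\|\le\sqrt2\epsilon$. Also $\mathrm{def}(\Delta)\le2\sqrt\epsilon+\epsilon$ and $\mathrm{def}(\Sigma)\le2\epsilon$. Therefore
$$\|T^*T-1\|\le4\epsilon,\qquad\mathrm{def}(T)\le5\sqrt\epsilon .$$
So $T^*T$ is invertible, and
$$P=1-T(T^*T)^{-1}T^*$$
is a compact projection on $\cY$. We have $\|P-(1-TT^*)\|\le4\epsilon$ and $\|T\|\le2$. Hence
\begin{equation}\label{comm}
\mathrm{def}(P)\le8\epsilon+20\sqrt\epsilon\le28\sqrt\epsilon .
\end{equation}

\emph{Step 3. The range of $P$.} By Lemma \ref{module}, $\cX\otimes_q\cM=0$, and $\cY\otimes_q\cM=\cM$ with $\cA$ acting by $\sigma$. So $P$ induces the identity on $\cY\otimes_q\cM$.

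Since $P$ is compact and $\cQ$ is unital, $P\cY$ is isomorphic to $f\cQ^l$ for some $l\ge2$ and some projection $f\in M_l(\cQ)$. Represent $f$ by projections $f_n$ of rank $k_n'$ on $\C^{lk_n}$. The reduction of $P\cY$ over $\cM$ is $\cM$, so $\lim_\alpha k_n'/k_n=1$. We may take $f_n$ to be the projection onto the first $k_n'$ coordinates. This identifies the adjointable operators on $P\cY$ with $\cQ'$.

We now have two identifications of $P\cY\otimes_q\cM$ with $\cM$, one from $\cY$ and one from $f$. They differ by a unitary of $\cM$, which lifts to a unitary of $\cQ'$. After conjugating by this lift, the unital completely positive map
$$\varphi(a)=Pu(a)P\in\cQ'$$
satisfies $q'\circ\varphi=\sigma$. The trace $\tau$ is faithful on $\cA$, so $\sigma$ is isometric. Hence so is $\varphi$.

Finally,
$$\|\varphi(ab)-\varphi(a)\varphi(b)\|=\|Pu(a)(1-P)u(b)P\|\le\|Pu(a)-u(a)P\|\,\|b\| .$$
Choose $S$ so that each $a\in\mathcal F$ is within $\eta/4$ of the span of $\{\lambda_s \ | \ s\in S\}$, and then take $\epsilon$ small. By \eqref{comm}, the right hand side is at most $\eta\|b\|$.
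\end{proof}

\section{Topological free entropy dimension in reduced group C$^*$ algebras}

\subsection{Existence of norm-microstates}

\begin{theorem}\label{mf}
A group in $\cP$ is matricial field if and only if it is hyperlinear.
\end{theorem}
\begin{proof}
A matricial field group is clearly hyperlinear. Conversely, let $\sigma:C^*_r(G)\to\cM$ be trace preserving, and apply Theorem \ref{lift} with $\mathcal F=\{\lambda_s \ | \ s\in S\}$. The map $\varphi$ is isometric, trace preserving and $\eta$-multiplicative on $\mathcal F$. In particular, each $\varphi(\lambda_s)$ is within $\eta$ of a unitary of $\cQ'$. Represent these unitaries by sequences of unitary matrices, and select a suitable coordinate $n$. Letting $S$ increase to $G$ and $\eta$ decrease to $0$ rapidly enough, we obtain the maps of Definition 2.1.
\end{proof}

\begin{theorem}\label{ex}
The following groups are matricial field. In particular, their reduced C$^*$ algebras are MF.
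\begin{enumerate}
\item Every group having a finite series of normal subgroups whose quotients are finitely generated free groups.
\item The braid group $B_n$, for every $n$.
\item The group $\mathrm{Aut}(F_2)$, and the mapping class group of a closed orientable surface of genus at most $2$ with any finite number of marked points.
\item The fundamental group of a bundle over a closed surface whose fibre is a closed surface of genus at least $2$.
\item Every residually finite fundamental group of a finite graph of a-T-menable groups.
\item Every countable subgroup of $GL_2$ over a field, and every discrete subgroup of a finite product of groups $SO(n,1)$ and $SU(n,1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{mf}, it suffices to check that each group lies in $\cP$ and is locally residually finite. Free groups, surface groups and their finite extensions are exact and a-T-menable.

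The groups in (1) lie in $\cP$ by Lemma \ref{virt}. They are iterated split extensions of finitely generated residually finite groups, so they are residually finite by Mal'cev's theorem. The pure braid group $PB_n$ is of this type, since the kernel of $PB_{j+1}\to PB_j$ is free of rank $j$. It has finite index in $B_n$, and (2) follows from Lemma \ref{virt}.

For (3), the group $\mathrm{Aut}(F_2)$ is an extension of $GL_2(\Z)$ by $F_2$. It is residually finite by Baumslag's theorem on automorphism groups of finitely generated residually finite groups. For mapping class groups we refer to \cite{FM}; they are residually finite. The Birman exact sequences give a normal series of the pure mapping class group, whose quotients are free groups or surface groups, except for the top one. The top quotient is trivial in genus $0$ and is $SL_2(\Z)$ in genus $1$. In genus $2$ it is the mapping class group of the closed surface, which is an extension by $\Z/2$ of that of the sphere with six marked points. Lemma \ref{virt} applies in each case.

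A group in (4) has a finite index subgroup that is an extension of a surface group, or of the trivial group, by the fundamental group $N$ of the fibre. Since $N$ has trivial center, this extension embeds in the product of $\mathrm{Aut}(N)$ and the quotient. So it is residually finite, and Lemma \ref{virt} applies.

The groups in (5) lie in $\cP$ by definition. Those in (6) are linear, and they are a-T-menable by \cite{GHW} and \cite{CCJJV}.
\end{proof}

\subsection{Lower-bound of topological free entropy dimension}

\begin{theorem}\label{dense}
Let $G\in\cP$, and let $x=(x_1,\ldots,x_d)$ be self-adjoint generators of $C^*_r(G)$. Let $R>\max\|x_i\|$, $r\ge1$ and $\epsilon,\omega>0$. There are $m$, $\gamma$ and $k_0$ with the following property. For every $k\ge k_0$ and every $A\in\Gamma_R(x;k,m,\gamma)$, there are $k'$ with $|k'-k|\le\omega k$ and
$$B\in\Gt(x;k',\epsilon,P_1,\ldots,P_r)\quad\text{with}\quad\|A-B^{[k]}\|_2\le\omega .$$
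\end{theorem}
\begin{proof}
Otherwise there are $k_n\ge n$ and $A_n\in\Gamma_R(x;k_n,n,1/n)$ for which no such $B$ exists. The tuple $q((A_n))$ in $\cM$ has the same moments as $x$. So $x\mapsto q((A_n))$ extends to a unital trace preserving $*$-homomorphism $\sigma$.

Apply Theorem \ref{lift} with $\mathcal F=\{x_1,\ldots,x_d\}$. By induction on the degree, $\|P_j(\varphi(x))-\varphi(P_j(x))\|<\epsilon$ for $j\le r$ when $\eta$ is small enough. Since $\varphi$ is isometric, $\|P_j(\varphi(x))\|$ differs from $\|P_j(x)\|$ by less than $\epsilon$. Represent $\varphi(x)$ by self-adjoint tuples $B_n$ of size $k_n'$ and norm at most $R$. As $q'\circ\varphi=\sigma$, we have $\lim_\alpha\|A_n-B_n^{[k_n]}\|_2=0$. So $B_n$ has all the required properties for $n$ in a set belonging to $\alpha$. This is a contradiction.
\end{proof}

\begin{theorem}\label{equal}
Let $G\in\cP$, and let $x_1,\ldots,x_d$ be any self-adjoint generators of $C^*_r(G)$. Then
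$$\delta_{top}(x_1,\ldots,x_d)\ge\delta_0(x_1,\ldots,x_d),$$
where $\delta_0$ is computed with the canonical trace. If $G$ has no nontrivial amenable normal subgroup, then equality holds.
\end{theorem}
\begin{proof}
Fix $r$, $\epsilon$ and $0<\omega<1/2$, and take $m$ and $\gamma$ from Theorem \ref{dense}. Write $\Omega_{k'}=\Gt(x;k',\epsilon,P_1,\ldots,P_r)$. For $|k'-k|\le\omega k$, the map $B\mapsto B^{[k]}$ is $2$-Lipschitz for the norms $\|\cdot\|_2$. So for large $k$, the images of $\omega$-nets of the sets $\Omega_{k'}$ come within $3\omega$ of every point of $\Gamma_R(x;k,m,\gamma)$. Moving the centers into this set, we get
$$\nu_2(\Gamma_R(x;k,m,\gamma),6\omega)\le\sum_{|k'-k|\le\omega k}\nu_2(\Omega_{k'},\omega).$$
The sum has at most $2k$ terms. Hence
$$\limsup_{k\to\infty}\frac{\log\nu_2(\Gamma_R(x;k,m,\gamma),6\omega)}{k^2}\le(1+\omega)^2\limsup_{k\to\infty}\frac{\log\nu_2(\Omega_k,\omega)}{k^2}.$$
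Take the infimum over $m$ and $\gamma$, and then over $r$ and $\epsilon$. Divide by $-\log\omega$ and let $\omega\to0$. By \eqref{dtop} and \eqref{dzero}, $\delta_0(x)\le\delta_{top}(x)$.

If $G$ has no nontrivial amenable normal subgroup, then $C^*_r(G)$ has a unique tracial state \cite{BKKO}. The reverse inequality is then \cite[Theorem 5.1]{HS}.
\end{proof}

\subsection{Values for iterated semidirect products of free groups}

\begin{theorem}
Suppose that $G$ has normal subgroups $1=N_0\subset\cdots\subset N_l=G$, with $l\ge2$, such that each $N_i/N_{i-1}$ is a nonabelian free group of finite rank. Then
$$\delta_{top}(x_1,\ldots,x_d)=1$$
for every family of self-adjoint generators of $C^*_r(G)$. This applies to the pure braid group $PB_n$ modulo its center, for $n\ge4$.
\end{theorem}
\begin{proof}
The group $G$ is finitely presented, residually finite and in $\cP$. An amenable normal subgroup has trivial image in $N_l/N_{l-1}$, then in $N_{l-1}/N_{l-2}$, and so on. Hence it is trivial, and Theorem \ref{equal} gives $\delta_{top}(x)=\delta_0(x)$.

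The von Neumann algebra $L(G)$ is diffuse and embeds in $\cM$, so $\delta_0(x)\ge1$ by \cite{J2}. The subgroup $N_1$ is infinite, finitely generated, normal and of infinite index. So the first $L^2$-Betti number of $G$ vanishes \cite{Ga}. For an infinite finitely presented sofic group, this implies that $L(G)$ is strongly $1$-bounded \cite{Sh1}. Hence $\delta_0(x)\le1$ for every finite family of generators \cite{J3}.

Finally, $PB_n$ modulo its center is isomorphic to the kernel of $PB_n\to PB_2$. This group has a normal series with quotients $F_{n-1},\ldots,F_2$.
\end{proof}

\begin{remark}
The case $G=F_p\times F_p$ is \cite[Theorem 5.5]{HS}.
\end{remark}

\begin{remark}
The matrix models constructed here are approximate representations. We do not show that they can be chosen to be homomorphisms, which is achieved for other groups in \cite{LM}, \cite{MT} and \cite{GKMP}. We also make no claim about infinite groups with property (T), or about mapping class groups of genus at least $3$.
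\end{remark}

\begin{thebibliography}{99}

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{BK} B. Blackadar, E. Kirchberg, Generalized inductive limits of finite-dimensional C$^*$-algebras, Math. Ann. 307 (1997).

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, C$^*$-simplicity and the unique trace property for discrete groups, Publ. Math. IH\'ES 126 (2017).

\bibitem{BO} N. Brown, N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem{CH} A. Connes, N. Higson, D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante, C. R. Acad. Sci. Paris 311 (1990).

\bibitem{Cu} J. Cuntz, $K$-theoretic amenability for discrete groups, J. Reine Angew. Math. 344 (1983).

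\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{Ga} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, Publ. Math. IH\'ES 95 (2002).

\bibitem{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor, G. Patchell, A new source of purely finite matricial fields, arXiv:2603.24502.

\bibitem{GKM} D. Gao, S. Kunnawalkam Elayavalli, M. Mj, Strongly converging unitary representations for extensions by exact groups, arXiv:2607.29571.

\bibitem{GHW} E. Guentner, N. Higson, S. Weinberger, The Novikov conjecture for linear groups, Publ. Math. IH\'ES 101 (2005).

\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{red}(F_2))$ is not a group, Ann. of Math. 162 (2005).

\bibitem{HS} D. Hadwin, J. Shen, Topological free entropy dimension in unital C$^*$-algebras, arXiv preprint, 2007.

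\bibitem{HK} N. Higson, G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. 144 (2001).

\bibitem{J1} K. Jung, A free entropy dimension lemma, Pacific J. Math. 211 (2003).

\bibitem{J2} K. Jung, The free entropy dimension of hyperfinite von Neumann algebras, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{J3} K. Jung, Strongly $1$-bounded von Neumann algebras, Geom. Funct. Anal. 17 (2007).

\bibitem{KR} E. Kirchberg, M. R{\o}rdam, Central sequence C$^*$-algebras and tensorial absorption of the Jiang--Su algebra, J. Reine Angew. Math. 695 (2014).

\bibitem{KW} E. Kirchberg, S. Wassermann, Permanence properties of C$^*$-exact groups, Doc. Math. 4 (1999).

\bibitem{LM} L. Louder, M. Magee, Strongly convergent unitary representations of limit groups, J. Funct. Anal. 288 (2025).

\bibitem{MT} M. Magee, J. Thomas, Strongly convergent unitary representations of right-angled Artin groups, arXiv:2308.00863.

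\bibitem{MaTh} V. Manuilov, K. Thomsen, Semi-invertible extensions of C$^*$-algebras, arXiv:1005.1999.

\bibitem{MN} R. Meyer, R. Nest, The Baum--Connes conjecture via localisation of categories, Topology 45 (2006).

\bibitem{PS} T. Pytlik, R. Szwarc, An analytic family of uniformly bounded representations of free groups, Acta Math. 157 (1986).

\bibitem{RS} T. Rainone, C. Schafhauser, Crossed products of nuclear C$^*$-algebras and their traces, Adv. Math. 347 (2019).

\bibitem{Sch} C. Schafhauser, A new proof of the Tikuisis--White--Winter theorem, J. Reine Angew. Math. 759 (2020).

\bibitem{Sh1} D. Shlyakhtenko, Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded, J. Operator Theory 85 (2021).

\bibitem{Sh2} D. Shlyakhtenko, On the isomorphism of semicircular algebras: free complementation in free group factors, arXiv:2610.19590.

\bibitem{Shu} T. Shulman, Homotopy lifting, asymptotic homomorphisms, and traces, arXiv:2508.00125.

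\bibitem{TWW} A. Tikuisis, S. White, W. Winter, Quasidiagonality of nuclear C$^*$-algebras, Ann. of Math. 185 (2017).

\bibitem{Tu} J.-L. Tu, The Baum--Connes conjecture and discrete group actions on trees, $K$-Theory 17 (1999).

\bibitem{V1} D. Voiculescu, A note on quasi-diagonal C$^*$-algebras and homotopy, Duke Math. J. 62 (1991).

\bibitem{V3} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory III, Geom. Funct. Anal. 6 (1996).

\bibitem{Voi} D. Voiculescu, The topological version of free entropy, Lett. Math. Phys. 62 (2002).

\end{thebibliography}
\end{document}
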